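\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Lin}{{\mathcal L}}
\newcommand{\bs}{\backslash}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thA}{Classification Theorem}
\newtheorem*{thB}{Commensurability Theorem}
\newtheorem*{thC}{Arithmetic Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Measure equivalence classification of non-geometric 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the fundamental groups of irreducible non-geometric 3-manifolds
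with empty or toral boundary up to measure equivalence. Unless every piece
is arithmetic, two such groups are measure equivalent exactly when the
manifolds have finite covers that differ only by certain modifications of
their Seifert pieces. For closed manifolds, integrable measure equivalence
is then the same as commensurability. When every piece is arithmetic the
classification is by an infinite linear system, and we find closed manifolds
whose groups are integrably measure equivalent but not quasi-isometric.
\end{abstract}
\maketitle

\section{Introduction}

Behrstock and Neumann \cite{BN1,BN2} classified the groups of most
non-geometric $3$--manifolds up to quasi-isometry, and asked how far this
relation is from commensurability. It can be very far: all closed
non-geometric graph manifolds have quasi-isometric groups. Here we solve the
classification problem for measure equivalence, Gromov's measurable
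counterpart of quasi-isometry \cite{Gr}, with no restriction on the pieces.
We also show that its integrable version detects commensurability, with one
necessary class of exceptions. All $3$--manifolds will be compact,
connected, orientable and irreducible, with empty or toral boundary.

A \emph{coupling} of two countable groups is a non-zero standard measure
space with commuting measure preserving actions of the groups, each having a
fundamental domain of finite measure. The groups are \emph{measure
equivalent} if a coupling exists. They are \emph{integrably} measure
equivalent if the domains can be chosen so that the two associated cocycles
have integrable word length.

For geometric manifolds the classification is known. There are four classes:
finite groups, infinite amenable groups, the class of $F_2\times\Z$, and
lattices in $\Isom(\Hy^3)$; see the survey in \cite{G3}. Non-geometric
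manifolds will be compared by means of \emph{matchings}. A matching is a
non-negative solution of an explicit linear system, which records how the
pieces of a common cover would have to fit together. It is defined in Section
\ref{sec:match} for \emph{tidy} manifolds: those whose geometric
decomposition is along tori, and whose Seifert pieces are products
$F\times S^1$ with $F$ orientable of genus at least two. Every non-geometric
manifold has a tidy finite cover \cite{KL2,AFW}.

The answer usually has a simpler form. Call two tidy manifolds
\emph{siblings} if there is an isomorphism of their decomposition graphs,
preserving the types of the pieces, together with homeomorphisms between
corresponding tori, such that:
\begin{itemize}
\item at a hyperbolic piece, these extend to a homeomorphism of the pieces;
\item at a Seifert piece, the two bases have the same Euler characteristic
and, for suitable orientations, oriented fibers go to oriented fibers.
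\end{itemize}
For instance, changing the Euler numbers of Seifert pieces by shearing along
their fibers produces a sibling. Call a non-geometric manifold
\emph{totally arithmetic} if all its pieces are arithmetic hyperbolic. This
is the main case left aside in \cite{BN2}.

Our results are the following three theorems.

\begin{thA}
Two tidy manifolds $M$ and $M'$ have measure equivalent fundamental groups if
and only if they admit a matching. If $M$ is not totally arithmetic, this
happens if and only if $M$ and $M'$ have finite covers which are siblings.
The group of a non-geometric manifold is never measure equivalent to that of
a geometric one.
\end{thA}

\begin{thB}
Let $M$ and $M'$ be closed, with $M$ non-geometric and not totally
arithmetic. Their fundamental groups are integrably measure equivalent if and
only if $M$ and $M'$ are commensurable.
\end{thB}

\begin{thC}
There are two closed totally arithmetic manifolds whose fundamental groups
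are integrably measure equivalent but not quasi-isometric. In particular,
they have no finite covers which are homeomorphic or siblings.
\end{thC}

Growth is invariant under integrable measure equivalence (Bowen's appendix to
\cite{Au}), and Das and Tessera \cite{DT} separated the two geometries that
fiber over $\Hy^2$. So outside the totally arithmetic case, two closed
aspherical $3$--manifolds have integrably measure equivalent groups exactly
when they have the same Thurston geometry or are commensurable. We do not
know whether the existence of a matching is decidable for totally arithmetic
manifolds.

The closest earlier work is that of Kida \cite{Ki}, who showed that couplings
respect the Bass--Serre trees of certain amalgams of rigid groups, and of
Alvarez and Gaboriau \cite{AG} on free products. For hyperbolic pieces we use
the theorem of Bader, Furman and Sauer \cite{BFS} on integrable couplings;
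Section \ref{sec:sum} supplies the integrability. For Seifert pieces we use
an argument of Adams \cite{Ad} and Gaboriau's measure free factors \cite{G3}.
That integrability sees Euler numbers is the idea of \cite{DT}. Covers and
couplings are assembled in the manner of Leighton's theorem, as in
\cite{BN2,Ne,Wo}.

\section{Matchings}\label{sec:match}

From now on $M$ and $M'$ are tidy and oriented, with groups $\Gamma$ and
$\Gamma'$. Primes refer to $M'$. The decomposition graph has a vertex $v$ for
each piece $M_v$, and two opposite edges $e,\bar e$ for each decomposition
torus $T_e$. Components of $\partial M$ do not give edges. An edge \emph{at}
$v$ is one that starts at $v$, and its torus is oriented as part of
$\partial M_v$. Put $\Gamma_v=\pi_1M_v$ and $P_e=P_{\bar e}=H_1(T_e;\Z)$. Let
$\Lin_{ee'}$ be the set of linear isomorphisms
$L\colon P_e\otimes\R\to P_{e'}\otimes\R$. Determinants are taken in oriented
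bases of the lattices.

Let $v$ and $v'$ be hyperbolic. Consider an isometry $g$ of $\Hy^3$ such that
$\Gamma_v$ and $g^{-1}\Gamma'_{v'}g$ are commensurable. Their intersection
defines a common finite cover $N_g$ of the two pieces. Require that a
boundary torus of $N_g$ cover a decomposition torus in $M$ if and only if it
does so in $M'$. We then call the double coset $\Gamma'_{v'}g\Gamma_v$ a
\emph{state} of $(v,v')$. A torus $S\subset\partial N_g$ that covers $T_e$
and $T_{e'}$ determines a rational map $L_S\in\Lin_{ee'}$. Summing over these
tori, put
\[
\tau_g^{ee'}=\sum_S\deg(S\to T_e)\,\delta_{L_S}.
\]

For a Seifert piece $M_v=F_v\times S^1$, let $\chi_v=\chi(F_v)$ and let $f_v$
be the fiber. Let $c_e\in P_e$ be the boundary curve of $F_v$, oriented so
that $(c_e,f_v)$ is a positive basis. A \emph{state} of a Seifert pair
$(v,v')$ is a non-zero real number. If $L\in\Lin_{ee'}$ preserves the fiber
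direction, define $s,t,u$ by
\[
Lf_v=s\,f_{v'},\qquad Lc_e=t\,c_{e'}+u\,f_{v'}.
\]

\begin{definition}
A \emph{matching} consists of finite measures $\mu_{vv'}$ on the sets of
states and finite measures $\nu_{ee'}=\nu_{\bar e\bar e'}$ on $\Lin_{ee'}$,
not all zero, with $\int|\det L|\,d\nu_{ee'}<\infty$. For edges $e$ at $v$
and $e'$ at $v'$ we require the following. If $v$ and $v'$ have different
types then $\nu_{ee'}=0$. If they are hyperbolic then
\begin{equation}\tag{H}
\nu_{ee'}=\sum_g\mu_{vv'}(g)\,\tau_g^{ee'}.
\end{equation}
If they are Seifert then almost every $L$ preserves the fiber direction, and
\begin{align}
\sum_{e'\text{ at }v'}s_*\nu_{ee'}&=\mu_{vv'}
 &&\text{for each $e$ at $v$},\tag{S1}\\
\sum_{e\text{ at }v}s_*(|t|\,\nu_{ee'})&=\frac{\chi_v}{\chi_{v'}}\,\mu_{vv'}
 &&\text{for each $e'$ at $v'$}.\tag{S2}
\end{align}
The matching is \emph{finite} if the measures are finitely supported, with
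rational weights, on rational $L$ and $s$. When $M$ and $M'$ are closed, it
is \emph{strict} if $\det L>0$ almost everywhere and, for each Seifert pair,
$u$ is integrable and
\begin{equation}\tag{S3}
\sum_{e\text{ at }v}\ \sum_{e'\text{ at }v'}s_*(u\,\nu_{ee'})=0.
\end{equation}
\end{definition}

Each hyperbolic piece is the quotient of the complement of a family of
disjoint horoballs. We call this complement its \emph{neutered space}. Up to
a bounded error, $\frac12\bigl|\log|\det L_S|\bigr|$ is the distance by which
$g$ displaces the horoball at $S$ from the corresponding horoball for $M'$.

\begin{lemma}\label{lem:bounded}
Fix hyperbolic vertices $v,v'$, an edge $e$ at $v$, and a constant $C$. Only
finitely many states displace every horoball over $e$ by at most $C$.
\end{lemma}
\begin{proof}
Fix three horoballs over $e$, and a point $x$ on the boundary of the first.
Then $gx$ is within $C$ of the neutered space of $M'_{v'}$. After multiplying
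$g$ by an element of $\Gamma'_{v'}$, it lies in a fixed compact set. The
three corresponding horoballs for $M'$ then meet a fixed compact set. This
leaves finitely many possibilities for their centers, and so for $g$.
\end{proof}

\begin{proposition}\label{prop:finite}
Suppose $M$ is not totally arithmetic. If there is a matching, there is a
finite one. If there is a strict matching, there is a finite strict one.
\end{proposition}
\begin{proof}
We first show that each hyperbolic vertex $v$ has only finitely many states
of positive weight. If $\Gamma_v$ is non-arithmetic, it has finite index in
its commensurator \cite{Ma}, and this is clear. By Lemma \ref{lem:bounded}
and (H), the property passes to hyperbolic neighbors. So it suffices to bound
$|\det L|$ above and below on edges from a Seifert vertex $v$ to a hyperbolic
vertex.

On such an edge $L$ is a similarity of cusp cross-sections. Hence
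$|t|=k_{ee'}|s|$ for a constant $k_{ee'}>0$. Sum (S1) over the edges at $v$
that lead to hyperbolic vertices, and (S2) over those at $v'$. Comparing the
two sums bounds $|s|$ above and below, and hence also $|\det L|=|st|$.

By (S1), a Seifert vertex with a hyperbolic neighbor now has finitely many
states of positive weight, all rational. On an edge joining Seifert vertices
$v$ and $w$, the map $L$ is determined by the states $(s_v,s_w)$ at its ends,
and at $v$ the number $t$ is a fixed rational multiple of $s_w$. In the
closed case $f_w$ is proportional to $c_e+\alpha_ef_v$ for some
$\alpha_e\in\Q$, so $u=t\alpha_{e'}-s\alpha_e$. Suppose all neighbors of $v$
are Seifert, and put $k_v=\sum_e\alpha_e$. For a strict matching, (S1) and
(S2) turn (S3) into
\[
|s|\,k_v=k_{v'}\chi_v/\chi_{v'}\qquad\text{$\mu_{vv'}$--almost everywhere.}
\]
If $k_v\ne0$ this leaves at most two states, both rational. If $k_v=0$ it
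does not involve $s$. Call a Seifert vertex \emph{loose} if all its neighbors
are Seifert and, in the strict case, $k_v=0$. Only the loose vertices remain
to be treated.

Let $b$ be a large integer. In each loose coordinate of each measure, apply
the linear operation
\[
\delta_s\longmapsto
\frac{(b-|s|)\,\delta_{\pm1/b}+(|s|-1/b)\,\delta_{\pm b}}{b-1/b},
\qquad \pm=\sgn s .
\]
It preserves the integrals of $1$ and $s$ over each half-line. The equations
at $v$ are linear identities between measures in the variable $s_v$, and
their integrands are affine in $s_w$ on each half-line. So they are
preserved, as is the sign of $\det L$.

To check positivity, split each $\nu_{ee'}$ into finitely many parts by
fixing the signs and the non-loose coordinates. On a non-zero part the
integrals of $1$, $|s_v|$, $|s_w|$ and $|s_vs_w|$ are finite and positive.
The new weights are positive multiples of the integrals of
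\begin{gather*}
(b-|s_v|)(b-|s_w|),\qquad (b-|s_v|)(|s_w|-1/b),\\
(|s_v|-1/b)(b-|s_w|),\qquad(|s_v|-1/b)(|s_w|-1/b),
\end{gather*}
or of single such factors if only one end is loose. These are positive for
large $b$. We now have a non-zero non-negative solution of a finite linear
system with rational coefficients, so there is a rational one.
\end{proof}

\section{Summable cocycles}\label{sec:sum}

An \emph{embedding} of $K$ in $\Lambda$ is defined like a coupling, except
that the fundamental domain of $K$ may have infinite measure. Let $\Sigma$ be
one. Then $K$ preserves the finite measure on $X=\Lambda\bs\Sigma$. A
\emph{section} of a $\Lambda$--space $V$ is a measurable
$\Lambda$--equivariant map $\Sigma\to V$, and $K$ acts on sections by
$(k\phi)(\sigma)=\phi(k^{-1}\sigma)$. A coupling is integrable when there is
a section $\phi$ of $\Lambda$ with $\int_Xd(\phi,k\phi)<\infty$ for all $k$,
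and likewise with the groups exchanged.

For a countable $\Lambda$--set $Y$, let $L^0(Y)$ be the space of sections of
$\ell^1(Y)$. Let $L^1(Y)$ consist of those whose norm is integrable over $X$.
This is the $L^1$ space of $Z_Y=\Lambda\bs(\Sigma\times Y)$, which is a
disjoint union of quotients of $\Sigma$ by stabilizers of points of $Y$. If
the stabilizers are amenable, averaging over them gives a positive unital
$K$--equivariant projection
\begin{equation}\label{eq:proj}
L^\infty\bigl(\textstyle\bigsqcup\Sigma\bigr)\to L^\infty(Z_Y).
\end{equation}

Throughout, $G=\Isom(\Hy^3)$, and $H<G$ is the group of a fixed closed
orientable hyperbolic $3$--manifold. Its first $\ell^2$--Betti number
vanishes.

\begin{lemma}\label{lem:vanish}
Let $\Sigma$ be an embedding of $H$ in $\Lambda$.
\begin{enumerate}
\item If $Y$ has amenable stabilizers, then $H^1(H;L^1(Y))=0$.
\item If $Y$ is a free $\Lambda$--set, then $H^2(H;L^1(Y))=0$.
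\item If $Y$ is a free $\Lambda$--set, then $H^1(H;L^0(Y))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:proj} the module $L^\infty(Z_Y)$ is relatively injective, so
its bounded cohomology vanishes in positive degrees. For a hyperbolic group,
bounded cohomology surjects onto cohomology in degrees at least $2$, with any
isometric Banach coefficients \cite{Mi}. So $H^2$ and $H^3$ with coefficients
in $L^\infty(Z_Y)$ vanish. The closed range and Hahn--Banach theorems give
$H_2(H;L^1(Y))=0$. Now use Poincar\'e duality.

(2) Here $Z_Y\cong H\times Z_0$ as an $H$--space. In a hyperbolic group every
$\ell^1$ $1$--cycle bounds an $\ell^1$ $2$--chain \cite{AGe}, of comparable
norm by the open mapping theorem. Filling over $Z_0$ gives
$H_1(H;L^1(Y))=0$, and we use duality again.

(3) Take a finite generating set of $H$ that contains a basis of a free
subgroup of rank $3$. Each orbit in $Z_Y$ is a copy of the Cayley graph, and
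a cocycle is a closed $1$--form $\beta$ on each orbit. Regard $X$ as a graph
too, with one edge for each point and generator. The sum $w$ of $|\beta|$
over the edges above a given edge of $X$ is finite. Normalize $X$ to have
measure $1$.

Call an edge of $X$ \emph{good} if it is labelled by one of the three free
generators and has $w\le N$. Choose $N$ so that the good edges have measure
greater than $2$. Repeatedly delete all points with at most two remaining
good edges, along with those edges. The deleted edges have measure at most
$2$, so a set $A\subset X$ of positive measure survives. By exhaustion it
suffices to find a primitive of $\beta$ over $HA$.

In each orbit over $HA$, the points above $A$ and the good edges between them
form a forest with all degrees at least $3$. On such a forest
\begin{equation}\label{eq:cheeger}
\sum|\xi|^p\le C\sum|d\xi|^p\qquad(p=1,2)
\end{equation}
for finitely supported $\xi$. For $p=1$ the coarea formula extends this to
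all $\xi$ that tend to zero.

Give each edge the weight $D=\min(1,N/w)$. Then $D\beta\in L^2$, so $D\beta$
is square summable on almost every orbit. Since the first $\ell^2$--Betti
number vanishes, the space of $\ell^2$ $1$--forms is
$\mathcal Z\oplus\mathcal B$, where $\mathcal Z$ and $\mathcal B$ are the
closures of the finite cycles and of the finitely supported coboundaries. Let
$\mathcal Z'$ be the closure of $D^{-1}(\text{finite cycles})$, and
$\mathcal B'$ the closure of $D\mathcal B$. These are orthogonal. They depend
equivariantly on a point of $X$, and so define Hilbert modules over
$L^\infty(X)\rtimes H$. The operator $D$ is bounded, injective and
equivariant. It maps $\mathcal Z'$ densely into $\mathcal Z$, and
$\mathcal B$ densely into $\mathcal B'$. Von Neumann dimensions are therefore
preserved, so $\mathcal Z'\oplus\mathcal B'$ is almost surely the whole
space.

Since $\beta$ is closed, $D\beta\perp\mathcal Z'$. Hence on almost every
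orbit there are finitely supported $\xi_n$ with $D\,d\xi_n\to D\beta$ in
$\ell^2$. By \eqref{eq:cheeger} with $p=2$, they converge pointwise to a
primitive $\xi$ of $\beta$ which is square summable on the forest. There is
only one such primitive, so $\xi$ is a measurable function on $Z_Y$.
Integrating \eqref{eq:cheeger} with $p=1$ over the space of orbits shows that
$\xi$ is integrable over the preimage of $A$. So it is summable on almost
every fiber over $A$, and then on almost every fiber over $HA$, because
$d\xi=\beta$.
\end{proof}

\begin{proposition}\label{prop:quasi}
Let $\Sigma$ be an embedding of $H$ in $\Lambda$, let $V$ be a countable
$\Lambda$--set, and let $Y$ be a countable free $\Lambda$--set. Suppose
$q\colon V\times V\to\ell^1(Y)$ is equivariant and
$\|q(a,b)+q(b,c)-q(a,c)\|$ is bounded. For each section $\phi$ of $V$ there
is $\xi\in L^0(Y)$ such that
\[
q(\phi,h\phi)-(h\xi-\xi)\in L^1(Y)\qquad\text{for all }h\in H.
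\]
\end{proposition}
\begin{proof}
The map $h\mapsto q(\phi,h\phi)$ is a cocycle with values in $L^0(Y)/L^1(Y)$.
The first cohomology of this module vanishes, by Lemma \ref{lem:vanish}(2,3)
and the long exact sequence.
\end{proof}

\begin{proposition}\label{prop:taut}
Every coupling $\Omega$ of $H$ with itself has a measurable map
$\Phi\colon\Omega\to G$ with $\Phi((h,h')\omega)=h'\Phi(\omega)h^{-1}$.
\end{proposition}
\begin{proof}
For integrable couplings this is the theorem of Bader, Furman and Sauer
\cite{BFS}. We show that $\Omega$ is integrable.

Let $Y$ be the edge set of a Cayley graph of $H$. Mineyev \cite{Mi}
constructed a map $q$ as in Proposition \ref{prop:quasi}, with $V=H$ and
$\partial q(a,b)=\delta_b-\delta_a$. Choose a section $\phi$ of $H$, take the
resulting $\xi$, and put
\[
\rho_\omega(a)=\inf\{\|\eta\|_1:\ \partial\eta=
\delta_{\phi(\omega)}-\partial\xi(\omega)-\delta_a\}\qquad(a\in H).
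\]
Then $\rho(a)+\rho(b)\ge d(a,b)$. Also
$\|h\rho-\rho\|_\infty\le\|q(\phi,h\phi)-(h\xi-\xi)\|_1$, which is
integrable.

Dress constructed a canonical, hence equivariant, retraction from the
functions satisfying $\rho(a)+\rho(b)\ge d(a,b)$ to the injective hull of
$H$, and it does not increase sup distances \cite[Proposition 3.1]{La}. Since
$H$ is hyperbolic, the hull lies within bounded distance of $H$
\cite[Proposition 1.3]{La}. Composing with an equivariant Borel map from the
hull to $H$ that moves points a bounded distance gives an integrable section.
The other direction is symmetric.
\end{proof}

We next consider actions on trees, always without inversions. A bounded set
of vertices has a center, which is a vertex or the midpoint of an edge. An
invariant orientation of the edges lets us replace a midpoint by a vertex
equivariantly, and we do so without comment.

\begin{lemma}[after Adams \cite{Ad}]\label{lem:adams}
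Let $K$ be non-amenable, with an infinite cyclic central subgroup $A$. Let
$\Sigma$ be an embedding of $K$ in a group $\Lambda$ which acts on a
countable tree with amenable edge stabilizers. Then the vertex set has an
$A$--invariant section.
\end{lemma}
\begin{proof}
The largest $A\times\Lambda$--invariant set that carries such a section is
$K$--invariant. Passing to its complement, we may suppose that it is null.

The vertices and ends form a compact space, with the topology generated by
half-trees. Since $A$ is amenable, the space of probability measures on it
has an $A$--invariant section. Such a measure gives no mass to vertices, as
we could otherwise take the center of its largest atoms. Nor can it charge
triples of distinct ends, as taking medians would give a measure on vertices.
So it is supported on at most two ends. Invariant sections can be averaged,
so there is one with maximal support, and this support is $K$--invariant.

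Choose any section of the vertex set. Average the uniform measures on the
first $n$ edges of the rays from it to these ends. This gives asymptotically
$K$--invariant probability densities on $Z_E$, where $E$ is the edge set. By
\eqref{eq:proj} there is then a $K$--invariant mean on
$L^\infty(\bigsqcup\Sigma)$, and hence on $\ell^\infty(K)$. This is a
contradiction.
\end{proof}

Let $\T$ and $\T'$ be the Bass--Serre trees of $M$ and $M'$. In these trees a
path of two edges has cyclic or trivial stabilizer, and a path of three edges
has trivial stabilizer.

\begin{proposition}\label{prop:fix}
Let $K$ be a lattice in $G$, or a non-amenable group with an infinite cyclic
central subgroup. For every embedding $\Sigma$ of $K$ in $\Gamma'$, the
vertex set of $\T'$ has a $K$--invariant section.
\end{proposition}
\begin{proof}
Let $Y$ be the set of oriented paths of three edges. It is a free
$\Gamma'$--set.

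If $A$ is the central subgroup, take $\phi$ from Lemma \ref{lem:adams}. All
the sections $k\phi$ are $A$--invariant. Any two are almost everywhere within
distance $2$. Otherwise we would obtain an $A$--invariant section of $Y$ over
a non-null set, and so an $A$--invariant subset of $\Sigma$ of finite
positive measure. This is impossible, as $A$ has a fundamental domain. The
center of $\{k\phi(\sigma):k\in K\}$ is the section we want.

Next let $K=H$. Let $q(a,b)$ be the sum of $\delta_y-\delta_{\bar y}$ over
the subpaths $y\in Y$ of $[a,b]$, as for Brooks quasimorphisms. Define
$c(a,b)\in\ell^1(E)$ in the same way using oriented edges. Then $q$ satisfies
the hypothesis of Proposition \ref{prop:quasi}. The map
$\ell^1(Y)\to\ell^1(E)$ that takes a path to its middle edge takes $q$ to
within $4$ of $c$. So for any section $\phi$, the cocycle $c(\phi,h\phi)$ is
cohomologous in $L^0(E)$ to one with values in $L^1(E)$. By Lemma
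\ref{lem:vanish}(1) it equals $h\eta-\eta$ for some $\eta\in L^0(E)$. The
function $a\mapsto\|c(\phi,a)+\eta\|_1$ is then $H$--invariant, and tends to
infinity with $d(\phi,a)$. Take the center of the set where it is within $1$
of its infimum.

For a general lattice, $K\bs(G\times\Sigma)$ is an embedding of $H$ in
$\Gamma'$. Here $K$ acts on $G$ from the right and $H$ from the left. Average
an $H$--invariant section over $H\bs G$. This gives a $K$--invariant section
of the probability measures on the vertex set. Take the center of the largest
atoms.
\end{proof}

\section{Couplings give matchings}\label{sec:nec}

We use two elementary facts. The first is a form of recurrence.
\begin{itemize}
\item[(R)] If an embedding of $A$ in $A'$ maps equivariantly to a countable
$A\times A'$--set, then the stabilizer of almost every value projects onto a
finite index subgroup of $A$.
\end{itemize}
Indeed, the quotient of the countable set by $A'$ inherits a finite
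$A$--invariant measure.

For the second, let $\Sigma$ be a countable union of couplings of $A$ and
$A'$. For an invariant subset $U$, let $\deg U$ be the measure of $A'\bs U$
and $\deg'U$ the measure of $A\bs U$. For the coupling defined by a common
cover of two spaces, these are the two covering degrees. The \emph{index} of
$\Sigma$ is the invariant function $j=d\deg'/d\deg$.
\begin{itemize}
\item[(I)] The index is preserved by non-singular equivariant maps.
\end{itemize}
Indeed, the image of the measure on a sub-coupling has an invariant density,
which multiplies $\deg$ and $\deg'$ alike.

\subsection*{The trees}
Let $\Sigma$ be a coupling of $\Gamma$ and $\Gamma'$. Apply Proposition
\ref{prop:fix} to one vertex group of $\T$ in each conjugacy class, and
translate. We obtain maps $\psi_\sigma$ from the vertices of $\T$ to those of
$\T'$, with
$\psi_{(\gamma,\gamma')\sigma}=\gamma'\psi_\sigma\gamma^{-1}$. In the same
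way we obtain maps $\psi'_\sigma$ in the other direction.

By (R), the vertex $\psi'_\sigma\psi_\sigma(a)$ has a finite orbit under the
stabilizer of $a$, so it is $a$. By symmetry $\psi'_\sigma$ is inverse to
$\psi_\sigma$. Let $a,b$ be adjacent, and let $x$ be the second vertex of
$[\psi_\sigma a,\psi_\sigma b]$. By (R), $\psi_\sigma^{-1}x$ has a finite
orbit under the stabilizer of the edge $ab$. So it is $a$ or $b$, and hence
$x=\psi_\sigma b$. Thus $\psi_\sigma$ is almost surely an isomorphism of
trees.

Choose lifts to the trees of the vertices and edges under discussion, and
keep the same names for them. The sets
\[
\Sigma_{vv'}=\{\sigma:\psi_\sigma v=v'\},\qquad
\Sigma_{ee'}=\Sigma_{\bar e\bar e'}=\{\sigma:\psi_\sigma e=e'\}
\]
are null or are couplings of the respective stabilizers. Taking one edge from
each orbit in the unions, we have
\begin{equation}\label{eq:dec}
\Gamma'_{v'}\bs\Sigma_{vv'}=\bigsqcup_{e'\text{ at }v'}P_{e'}\bs\Sigma_{ee'},
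\qquad
\Gamma_v\bs\Sigma_{vv'}=\bigsqcup_{e\text{ at }v}P_e\bs\Sigma_{ee'}.
\end{equation}
A lattice in $G$ is not measure equivalent to a group with infinite center
\cite{Ad,MS}, so $\psi_\sigma$ preserves the types of vertices.

\subsection*{Hyperbolic vertices}
The space $(\Gamma_v\times\Gamma'_{v'})\bs(G\times\Sigma_{vv'}\times G)$ is a
coupling of $H$ with itself. Take $\Phi$ from Proposition \ref{prop:taut} and
put $g=y^{-1}\Phi(x,\sigma,y)\,x$. This defines a map to $G$ on
$(H\bs G)\times\Sigma_{vv'}\times(H\bs G)$, which is again a coupling of
$\Gamma_v$ and $\Gamma'_{v'}$. The pair $(\gamma,\gamma')$ takes $g$ to
$\gamma'g\gamma^{-1}$.

Let $\xi_e$ be the parabolic point fixed by $P_e$. Over $\Sigma_{ee'}$, the
point $g^{-1}\xi_{e'}$ is $P_{e'}$--invariant and $P_e$--equivariant. Its
distribution is a finite $P_e$--invariant measure on the sphere, so
$g\xi_e=\xi_{e'}$. Hence $g=g_v(\sigma)$ is determined by $\psi_\sigma$ and
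takes countably many values. By (R), applied in both directions, each value
represents a state.

Let $\mu_{vv'}(g)$ be the measure of the set where $g_v=g$. On $\Sigma_{ee'}$
let $L(\sigma)$ be the linear map induced by $g_v(\sigma)$, and put
$\nu_{ee'}=L_*\deg$. The stabilizer of $g$ in $P_e\times P_{e'}$ consists of
the integral points on the graph of $L$. The $P_e\times P_{e'}$--orbits of
the elements of a state that take $\xi_e$ to $\xi_{e'}$ correspond to the
tori of $N_g$ over $e$ and $e'$. So (H) holds, and by (I) the index of
$\Sigma_{ee'}$ is $|\det L|$. If the other end $w$ of $e$ is also hyperbolic,
applying (R) to the pair $(g_v,g_w)$ shows that the two ends define the same
$L$.

\subsection*{Seifert vertices}
Put $K=\Gamma_v$, $K'=\Gamma'_{v'}$, $A=\langle f_v\rangle$ and
$A'=\langle f_{v'}\rangle$. Apply Lemma \ref{lem:adams} to the Cayley trees
of the free groups $K/A$ and $K'/A'$. We obtain $A\times A'$--invariant maps
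\[
b\colon\Sigma_{vv'}\to K/A,\qquad b'\colon\Sigma_{vv'}\to K'/A',
\]
equivariant for $K$ and $K'$ respectively. The level sets of $(b,b')$ are
couplings of $A$ and $A'$. Let $j_A$ be their index. It is
$K\times K'$--invariant.

As in \cite{MS}, let $B$ be the space of ergodic components of $A\times A'$.
Give it the measure $\deg$ of the $A\times A'$--action. Then $\{b'=1\}$ and
$\{b=1\}$ are fundamental domains in $B$ for $K'/A'$ and $K/A$. Over a
$K\times K'$--invariant set $U$ their measures are $\deg U$ and
$\int_Uj_A^{-1}\,d\deg'$, where now the degrees refer to $K\times K'$. So $B$
is a countable union of couplings of $K/A$ and $K'/A'$, and
\begin{equation}\label{eq:index}
j_B=j_K/j_A,
\end{equation}
where $j_K$ is the index of $\Sigma_{vv'}$. Every coupling of these two free
groups has index $\chi_v/\chi_{v'}$ \cite{G2}. Hence
$j_K=j_A\,\chi_v/\chi_{v'}$.

Suppose an edge $e$ at $v$ leads to a hyperbolic vertex $w$. Applying (R) to
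$A\times A'$ and $g_w$ shows that $Lf_v=s_vf_{v'}$ for some $s_v(\sigma)$,
and (I) gives $|s_v|=j_A$. Applying (R) to two such vertices at once shows
that $s_v$ does not depend on $e$. If $v$ has no hyperbolic neighbor, put
$s_v=j_A$. In both cases $s_v$ is invariant.

On an edge joining Seifert vertices $v$ and $w$, define $L$ by
$Lf_v=s_vf_{v'}$ and $Lf_w=s_wf_{w'}$. We claim that the index $j_P$ of
$\Sigma_{ee'}$ is again $|\det L|$. Since $K/A$ is a free $P_e/A$--set, the
maps $b,b'$ yield maps of the same kind for $P_e$ and $P_{e'}$. By
\eqref{eq:index}, the resulting space $B_e$ has index $j_P/|s_v|$ for $P_e/A$
and $P_{e'}/A'$. Let $p$ and $p'$ be the indices of $\langle f_w\rangle$ and
$\langle f_{w'}\rangle$ in these two groups. For these subgroups $B_e$ has
index $p\,j_P/(p'|s_v|)$. By (I), applied to $\Sigma_{ee'}\to B_e$, this
equals $|s_w|$. So $j_P=|s_vs_w|\,p'/p=|\det L|$.

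Put $\nu_{ee'}=L_*\deg$ and $\mu_{vv'}=(s_v)_*\deg$. The first equation of
\eqref{eq:dec} gives (S1). The second gives
\[
\sum_e s_*(|\det L|\,\nu_{ee'})=|s|\,\frac{\chi_v}{\chi_{v'}}\,\mu_{vv'},
\]
which is (S2). Finally $\int|\det L|\,d\nu_{ee'}=\deg'\Sigma_{ee'}<\infty$.
We have proved:

\begin{proposition}\label{prop:nec}
Every coupling of $\Gamma$ and $\Gamma'$ yields a matching.\qed
\end{proposition}

\section{Realizing matchings}\label{sec:real}

Call a coupling $E$ of two groups $P,P'\cong\Z^2$ \emph{linear} if it carries
an invariant measurable family of linear isomorphisms
$L\colon P\otimes\R\to P'\otimes\R$ and a measurable map
$\omega\colon E\to P'\otimes\R$ with
\[
\omega((p,p')\sigma)=\omega(\sigma)+p'-Lp.
\]
Its \emph{law} is $L_*\deg$.

Two linear couplings with the same law have an invariant \emph{joining}, that
is, an invariant measure on their product with the given marginals. To see
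this, let $Q$ be a fundamental square for $P'$, of area $1$. The map
$(\sigma,y)\mapsto(L(\sigma),\omega(\sigma)+y)$ on $E\times Q$ is
equivariant, and carries the measure to the product of the law with Lebesgue
measure. Take the relative product over this common factor. Note that the two
values of $\omega$ then differ by a bounded amount.

\begin{lemma}\label{lem:glue}
Let $\Gamma$ and $\Gamma'$ be the fundamental groups of finite graphs of
groups with edge groups $\Z^2$. For some non-empty set of pairs of vertices
let $\Sigma_{vv'}$ be a coupling of the vertex groups, and let it be empty
for the other pairs. Suppose $\Sigma_{vv'}$ has an equivariant map to the set
of bijections between the edges at $v$ and at $v'$ in the Bass--Serre trees.
Suppose the subset on which $e$ goes to $e'$ is linear, with a law
$\nu_{ee'}$ satisfying $\nu_{ee'}=\nu_{\bar e\bar e'}$. Then $\Gamma$ and
$\Gamma'$ are measure equivalent.
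\end{lemma}
\begin{proof}
By translation we have a space $\Sigma_{aa'}$ for every pair of vertices of
the two trees. For each pair of edges choose a joining of the linear
couplings at its two ends, equivariantly under $\Gamma\times\Gamma'$.

Fix a root $a$ in the first tree, and choose
$\sigma_a\in\bigsqcup_{a'}\Sigma_{aa'}$ according to the given measure.
Continue outwards, using the conditional measures of the joinings
independently on different edges. This produces an isomorphism $\psi$ of the
trees and a point $\sigma_b\in\Sigma_{b,\psi b}$ for every vertex $b$. Let
$\Sigma$ be the resulting measure space.

Moving the root across an edge does not change the measure, because the
joining has the right marginals. So the measure is
$\Gamma\times\Gamma'$--invariant, and every projection
$\{\psi a=a'\}\to\Sigma_{aa'}$ preserves measure. Now $\Gamma'$ has a
fundamental domain of finite measure in $\bigsqcup_{a'}\Sigma_{aa'}$, and
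$\Gamma$ has one in $\bigsqcup_a\Sigma_{aa'}$. Their preimages are
fundamental domains in $\Sigma$.
\end{proof}

\begin{proposition}\label{prop:hyp}
If $M$ has only hyperbolic pieces and there is a matching, then $\Gamma$ and
$\Gamma'$ are measure equivalent.
\end{proposition}
\begin{proof}
Let $\Sigma_{vv'}\subset G$ be the union of the states, with mass
$\mu_{vv'}(g)$ at $g$. Its two degrees are finite, since the measures
$\nu_{ee'}$ and $|\det L|\,\nu_{ee'}$ are. Each $g$ gives a bijection of
edges. If it takes $e$ to $e'$, it also gives an affine map between the
planes covering $T_e$ and $T_{e'}$. Let $\omega(g)$ be the image of a fixed
base point. By (H) the law is $\nu_{ee'}$, so Lemma \ref{lem:glue} applies.
\end{proof}

\begin{proposition}\label{prop:sib}
Siblings have measure equivalent fundamental groups.
\end{proposition}
\begin{proof}
In the graph of groups of $M$, replace each Seifert vertex group by
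$W_v\times\langle f_v\rangle$, where $W_v$ is free of rank $r=1-\chi_v$. Let
the curves $c_e$ map to distinct basis elements $x_e$ of $W_v$. Call the new
fundamental group $\Gamma^\flat$. Any assignment
$x_e\mapsto x_e^{\pm1}f_v^{n_e}$, $f_v\mapsto f_v^{\pm1}$ extends to an
automorphism of the new vertex group. So siblings have isomorphic groups
$\Gamma^\flat$, and it suffices to couple $\Gamma$ with $\Gamma^\flat$.

We claim that $\pi=\pi_1F_v$ and $W_v$ have free probability measure
preserving actions with the same orbits, in which $c_e$ acts as $x_e$. If
$M_v$ meets $\partial M$ this is clear, as the $c_e$ are part of a basis of
$\pi$. Otherwise write $\pi=U*_{\langle d\rangle}V$, where
$V=\langle a_1,b_1\rangle$ and $d=[a_1,b_1]$, and $U$ is free of rank $r-1$
on the $c_e$ and the remaining handle generators $a_2,b_2,\dots$.

Gaboriau \cite{G3} found a free action of $V$ whose orbit relation is the
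free product of that of $\langle d\rangle$ with another relation. The latter
is treeable of cost $1$ \cite{G1}. Co-induce this action to $\pi$. The result
is free, and $a_2$ acts ergodically because its orbits on $\pi/V$ are
infinite. Its orbit relation is generated by $U$ and a family of partial
isomorphisms whose domains have total measure $1$. Compose these on both
sides with elements of the full group of $a_2$, so that their domains
partition the space, and so do their ranges. They then form a single
transformation. Together with the basis of $U$, it generates the relation
with cost $r$. This is the cost of the relation, so these generators form a
treeing \cite{G1}. They therefore define a free action of $W_v$, which proves
the claim.

Let $\mathcal R$ be the common orbit relation. Then $\mathcal R\times\Z$ is a
coupling of the two vertex groups: $\pi$ and $W_v$ act on the two coordinates
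of $\mathcal R$, and the two fibers translate $\Z$ in opposite directions. A
point $(x,y)\in\mathcal R$ matches the edge $\gamma e$ with $\gamma'e$ when
$\gamma^{-1}x=\gamma'^{-1}y$. The set on which $e$ goes to $e$ is
$\{(x,c_e^nx)\}\times\Z$, which is linear with law $\delta_{\mathrm{id}}$.
Use the identity couplings at hyperbolic vertices and apply Lemma
\ref{lem:glue}.
\end{proof}

\begin{proposition}\label{prop:covers}
If there is a finite matching, then $M$ and $M'$ have finite covers which are
siblings. If there is a finite strict matching, they have homeomorphic finite
covers.
\end{proposition}
\begin{proof}
For each atom $L$ of $\nu_{ee'}$ put $\Lambda_L=P_e\cap L^{-1}P_{e'}$, and
take $n_L=\nu_{ee'}(L)/[P_e:\Lambda_L]$ copies of the torus with lattice
$\Lambda_L$. This torus covers both $T_e$ and $T_{e'}$. Scale the matching so
that all the $n_L$ and all the weights of hyperbolic states are integers,
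divisible by any integer we wish. For a hyperbolic state take $\mu_{vv'}(g)$
copies of $N_g$. By (H), these have exactly the required boundary tori.

Consider a Seifert state $s=\pm a'/a$, in lowest terms, and all the tori that
have this state at $(v,v')$. Their lattices meet $\langle f_v\rangle$ in
$\langle af_v\rangle$. By (S1), those over a given $e$ project to circles
which cover $c_e$ with total degree $n=\mu_{vv'}(s)/a$.

We construct a connected cover of $M_v$ with these tori over its edges. Let
the curves $c_e$ act on $n$ points with the required cycle types, and let any
other boundary curves of $F_v$ act trivially. As each $n_L$ is even, the
product of these permutations is even, and so is a commutator. One handle of
$F_v$ accounts for this commutator. On a second handle we use an $n$--cycle
and the identity. This gives a connected cover $\widetilde F\to F_v$ of
degree $n$. The required lattices prescribe the values, on boundary curves,
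of a homomorphism $\pi_1\widetilde F\to\Z/a$. These values sum to zero since
$a$ divides each $n_L$, so the homomorphism exists. Its graph defines the
cover we want.

In the same way we construct a cover of $M'_{v'}$ with lattices $L\Lambda_L$.
By (S2) its base has degree $n\chi_v/\chi_{v'}$ over $F_{v'}$, so the two
bases have the same Euler characteristic. The maps $L$ take $af_v$ to
$\pm a'f_{v'}$, with a common sign. Glue the pieces along the tori, in the
same pattern over $M$ and over $M'$. Corresponding components of the two
covers are siblings.

Suppose the matching is strict. The bases of corresponding Seifert pieces
then have the same number of boundary curves, and so are homeomorphic. Let
$\tilde c_i$ and $\tilde c'_i$ be the boundary curves of sections of the two
pieces. Since $\det L>0$, we have
$L\tilde c_i=\pm\tilde c'_i+m_ia'f_{v'}$ with a common sign. Write
$\tilde c_i=d_ic_e+k_if_v$ in $P_e$. Then $\sum k_i=0$, because
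$\sum\tilde c_i$ is null-homologous. The same holds over $M'$. Taking
$f_{v'}$--coefficients gives
\[
a'\sum m_i=\sum(d_iu_i+k_is)=\sum d_iu_i,
\]
which vanishes by (S3). So the maps on the tori extend to a homeomorphism of
the pieces, namely a product map composed with twists along vertical annuli.
\end{proof}

\begin{proof}[Proof of Classification Theorem]
A coupling yields a matching by Proposition \ref{prop:nec}. If $M$ is totally
arithmetic, the converse is Proposition \ref{prop:hyp}. Otherwise a matching
yields sibling covers by Propositions \ref{prop:finite} and
\ref{prop:covers}, and these yield a coupling by Proposition \ref{prop:sib}.

Suppose the group of a geometric manifold is measure equivalent to $\Gamma'$.
It is non-amenable, so a finite index subgroup $K$ satisfies the hypothesis
of Proposition \ref{prop:fix}. Apply (R) to the resulting section, with
$A=\Gamma'$ and $A'=K$. This gives a vertex of $\T'$ with a finite
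$\Gamma'$--orbit, which is impossible.
\end{proof}

\section{Commensurability}

\begin{proof}[Proof of Commensurability Theorem]
Commensurable groups are integrably measure equivalent. Conversely, let
$\Sigma$ be an integrable coupling. By the Classification Theorem $M'$ is
non-geometric, and we may assume both manifolds are tidy. By Propositions
\ref{prop:finite} and \ref{prop:covers}, it suffices to find a strict
matching. We keep the notation of Section \ref{sec:nec}. We shall choose the
signs of the $s_v$ more carefully, which does not affect the arguments there.

\emph{Tame functions.}
Fix a Seifert pair $(v,v')$, and write $f,f'$ for the fibers. For a function
$\theta$ on $\Sigma_{vv'}$ put
$\Delta_k\theta(\sigma)=\theta(k\sigma)-\theta(\sigma)$. Call $\theta$
\emph{tame} if $\Delta_k\theta$ is an integrable function on
$K'\bs\Sigma_{vv'}$ for each $k\in K$, and on $X'=K\bs\Sigma_{vv'}$ for each
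$k\in K'$.

Let $c\colon K'\times X'\to\R$ be a cocycle with each $c(k,\cdot)$ bounded.
Then $c(k,\cdot)=\Delta_k\theta$ for some tame $\theta$. Indeed, vertex
groups are undistorted \cite{KL2}, so $|c(k,\cdot)|\le C|k|$ for the word
length of $\Gamma'$. Let $\phi$ be an integrable section of $\Gamma'$, and
use McShane's formula
\[
\theta(\sigma)=-\inf_{k\in K'}\bigl(c(k,\sigma)+C\,|k\phi(\sigma)|\bigr).
\]
This is finite and has the required $K'$--differences. For $k\in K$ we have
$|\Delta_k\theta(\sigma)|\le C\,d(\phi(k\sigma),\phi(\sigma))$. Let $\kappa$
be the tame function obtained from the projection
$K'\to\langle f'\rangle=\Z$.

For tame $\theta$, the ergodic theorem gives limits
$D_k\theta=\lim_{n\to\pm\infty}\Delta_{k^n}\theta/n$. On $\Sigma_{ee'}$ these
are invariant functions, and they are linear in $k\in P_e$ and in
$k\in P_{e'}$. We extend them linearly to real vectors.

\emph{The signs.}
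Put $s_v=-D_f\kappa$. Then the number of $n$ with $|\kappa(f^n\sigma)|\le N$,
divided by $2N$, tends to $1/|s_v|$. Now $U=\{0\le\kappa<1\}$ is a
fundamental domain for $A'$. Apply the ergodic theorem for $A'$ to the
function $\#\{n:f^n\sigma\in U\}$ on $A\bs\Sigma_{vv'}$. It shows that the
same ratio tends to $1/j_A$. Hence $|s_v|=j_A$.

We claim that for tame $\theta$,
\begin{equation}\label{eq:drift}
D_p\theta=-D_{Lp}\theta\qquad\text{on $\Sigma_{ee'}$, for $p\in P_e$}.
\end{equation}
For $p\in P_e$ and $p'\in P_{e'}$ we have
$\theta((p^n,p'^m)\sigma)-\theta(\sigma)
=\Delta_{p^n}\theta(\sigma)+\Delta_{p'^m}\theta(\sigma)$.

Suppose $e$ leads to a hyperbolic vertex $w$. For $p$ in a sublattice,
$(p,Lp)$ preserves a level set of $g_w$, and this has finite measure. By
Poincar\'e recurrence $\theta$ is bounded along a subsequence of the orbit,
and \eqref{eq:drift} follows. Taking $\theta=\kappa$ shows that the new $s_v$
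agrees with the old one in this case.

Otherwise $e$ joins two Seifert vertices. For $\sigma\in U$ choose $m_n$ with
$(f^n,f'^{m_n})\sigma\in U$. Then $m_n/n\to s_v$. These points form an orbit
of a measure preserving transformation of $U$. The transformation preserves
the level sets of $(b,b')$ in $U$, which have finite measure. Recurrence
gives $D_f\theta=-s_vD_{f'}\theta$. This argument applies to functions that
are tame for either end of $e$. So \eqref{eq:drift} holds for both fibers,
and these span $P_e\otimes\R$.

\emph{Euler numbers.}
The map $k\mapsto\int\Delta_k\theta\,d\deg$ is a homomorphism on $K$, and
$\sum_ec_e=0$ in $H_1(K)$. By \eqref{eq:dec} and \eqref{eq:drift},
\begin{equation}\label{eq:balance}
\sum_{e,e'}\int_{\Sigma_{ee'}}D_{Lc_e}\theta\,d\deg=0.
\end{equation}
We have $D_{Lc_e}\kappa=u$, so $u$ is integrable. Taking for $\theta$ the
product of $\kappa$ with the indicator of an invariant set gives (S3).

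\emph{Orientations.}
Take $\theta$ from a cocycle $c$ that vanishes on $f'$. Then
$D_{Lc_e}\theta=t\,D_{c_{e'}}\theta$. For an edge $\ell$ of $\T'$ at $v'$,
let $\varphi_\ell=\sgn(t)/|s_v|$, where $t$ is computed on the edge that
$\psi_\sigma$ takes to $\ell$. This is an integrable function on $X'$, and it
depends equivariantly on $\ell$. Since $d\deg'=|st|\,d\deg$, equation
\eqref{eq:balance} becomes
\begin{equation}\label{eq:orient}
\sum_{e'}\int_{X'}\varphi_{e'}\;c(c_{e'},\cdot)=0.
\end{equation}

Identify the edges $\ell$ with the boundary lines of the universal cover of
$F_{v'}$. Let $\alpha$ be an arc from $\ell_1$ to $\ell_2$, and let $h$ be a
bounded $f'$--invariant function on $X'$. Take the cocycle that counts signed
intersections with the translates $\gamma\alpha$, giving $\gamma\alpha$ the
coefficient $\gamma h$. Each end of $\alpha$ contributes once to
\eqref{eq:orient}, and the two ends have opposite signs. So
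$\int(\varphi_{\ell_1}-\varphi_{\ell_2})h=0$ for all $h$, and
$\varphi_{\ell_1}=\varphi_{\ell_2}$.

Thus $\det L=st$ has the same sign on all edges at a Seifert vertex. The same
is clearly true at a hyperbolic vertex, and reversing an edge does not change
the sign. So the sign is constant along $\T$, and is an invariant function on
$\Sigma$. Pass to an invariant subset, and reverse the orientation of $M'$ if
necessary. The matching is now strict.
\end{proof}

\section{Totally arithmetic manifolds}

Arithmetic pieces have infinitely many states, indexed in part by the
vertices of a Bruhat--Tits tree. We arrange that every state forces the
presence of a more distant one. This rules out a quasi-isometry, but still
allows a matching whose weights decay geometrically.

\begin{proof}[Proof of Arithmetic Theorem]
Let $R=\Z[i,\frac12]$, and let $\Delta$ be the kernel of reduction
$\PGL_2(R)\to\PGL_2(\mathbb F_5)$ modulo $2+i$. This group is torsion-free.
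It acts on $\Hy^3$ and on the trivalent Bruhat--Tits tree $\mathcal X$ of
$\Q_2(i)$. Its vertex stabilizers are lattices commensurable with
$\PGL_2(\Z[i])$.

Let $\xi_1=\infty$, and let $\beta_1$ be an integer valued horofunction on
$\mathcal X$ that decreases towards $\xi_1$. The group $N_1<\Delta$ of
translations by $(2+i)R$ is dense in the $2$--adic translation group. So it
is transitive on each level set of $\beta_1$. The same applies to the lower
unipotent group, and $\operatorname{diag}(-1-i,1)\in\Delta$ exchanges the two
parity classes of vertices. Hence $\Delta$ is transitive on vertices.

Choose $\delta\in\Delta$ that exchanges the parity classes and moves $\xi_1$.
Put $\xi_2=\delta\xi_1$, $N_2=\delta N_1\delta^{-1}$ and
$\beta_2=\beta_1\circ\delta^{-1}$. Then $\beta_1-\beta_2$ takes odd values.
Let $r_1,o,r_2$ be the vertices on the line from $\xi_1$ to $\xi_2$ where it
equals $1,5,9$. Add a constant to both functions so that $\beta_2(r_2)=0$.

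Let $\mathcal A,\mathcal B,\mathcal C$ be the sets of vertices whose nearest
points in $[r_1,r_2]$ are $r_1,r_2,o$ respectively. At depth $n$ in these
rooted trees we have
\[
(\beta_1,\beta_2)=
\begin{cases}
(n+5-2k,\ n+4)&\text{in }\mathcal A,\\
(n+9,\ n-2k)&\text{in }\mathcal B,\\
(n+7,\ n+2)&\text{in }\mathcal C.
\end{cases}
\]
Here $k$ is the number of edges which the path from the root shares with the
ray to $\xi_1$ or $\xi_2$ respectively.

\emph{The manifolds.}
Let $\Gamma_0<\Delta$ be the pointwise stabilizer of $[r_1,r_2]$. Its
subgroup $\Gamma_0\cap N_2$ is transitive on each sphere of $\mathcal A$. We
need a finite index subgroup $\Gamma_1<\Gamma_0$ with the same orbits on
$\mathcal X$, and with
\[
\Gamma_1\cap N_2=\delta(\Gamma_1\cap N_1)\delta^{-1}.
\]

The closure of $\Gamma_0$ is a compact $2$--adic analytic group, so its
Frattini subgroup is open. Hence there is a finite index normal subgroup
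$\Gamma_{00}<\Gamma_0$ such that any subgroup meeting all its cosets has the
same closure as $\Gamma_0$. Choose lattices $P_1<\Gamma_0\cap N_1$ and
$P_2=\delta P_1\delta^{-1}<\Gamma_0$, deep enough to play ping-pong on small
discs about $\xi_1$ and $\xi_2$. In each coset of $\Gamma_{00}$ choose a
loxodromic element, with Schottky discs disjoint from each other and from all
the other discs. This is possible because the fixed point pairs of
$\Gamma_{00}$ are dense.

By Klein combination these elements and lattices generate a geometrically
finite free product $J$, with $J\cap N_i=P_i$. Geometrically finite subgroups
of Bianchi groups are separable \cite{ALR}. So some finite index subgroup
$\Gamma_1\supset J$ has $\Gamma_1\cap N_i=P_i$, as required.

Let $N$ and $N'$ be the neutered quotients of $\Hy^3$ by $\Gamma_1$ and by
the stabilizer $\Delta_o$. The points $\xi_1$ and $\xi_2$ give different
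cusps of $N$, since $\Gamma_1$ preserves $\mathcal A$ and $\mathcal B$. Let
$M'$ be the double of $N'$. Form $M$ from two oppositely oriented copies of
$N$. Glue the first cusp of each copy to the second cusp of the other by
$\delta$, and glue the remaining cusps by the identity. Both manifolds are
closed and totally arithmetic.

\emph{There is no quasi-isometry.}
Suppose there is one. By \cite{KL1} and \cite{Sc}, on each piece of the
universal cover it is uniformly close to an isometry. These isometries
commensurate the lattices and displace horoballs by uniformly bounded
amounts; compare \cite[\S4]{BN2}. On a plane between two pieces, the affine
maps from the two sides have the same linear part.

By Lemma \ref{lem:bounded}, the isometries that occur form a finite union
$\mathcal G$ of double cosets $\Delta_og\Gamma_1$. They lie in the extension
of $\PGL_2(\Q(i))$ by complex conjugation, which acts on $\mathcal X$. So
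$S=\{g^{-1}o:g\in\mathcal G\}$ is finite and $\Gamma_1$--invariant.

Given $g\in\mathcal G$, the adjacent piece across $\xi_1$ supplies
$\tilde g\in\mathcal G$ such that $g^{-1}\tilde g\delta$ is a translation
fixing $\xi_1$. Then $\beta_2(\tilde g^{-1}o)=\beta_1(g^{-1}o)$. Hence
$\beta_1(S)\subset\beta_2(S)$. Now let $x$ maximize $\beta_2$ on $S$. If
$x\notin\mathcal A$ then $\beta_1(x)>\beta_2(x)$. If $x\in\mathcal A$, some
$\Gamma_1$--translate of $x$ has $k=0$, and there $\beta_1=\beta_2(x)+1$. In
either case we have a contradiction.

\emph{There is a matching.}
Let $m$ be a finite $\Gamma_1$--invariant measure on the vertices of
$\mathcal X$. Pair each copy of $N$ with one copy of $N'$, and give the state
of $g\in\Delta$ the weight $m(g^{-1}o)$. Define the $\nu_{ee'}$ by (H). Since
$\Delta_o\bs\Delta$ is the vertex set, the measure $\sum_{e'}\nu_{ee'}$ at a
cusp $\xi$ is an image of $m$. The map in question sends $x=g^{-1}o$ to the
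pair consisting of the cusp $g\xi$ of $N'$ and the linear map induced by $g$.

At the cusps glued by the identity, the two sides agree. At $\xi_1$ the pair
depends only on $\Delta_ogN_1$, so it is a function of $\beta_1(x)$. At
$\xi_2$, after identification by $\delta$, it is the same function of
$\beta_1(\delta^{-1}x)=\beta_2(x)$. The integrals of $|\det L|$ are finite,
because the ratio of the two degrees of $N_g$ is constant. So we have a
matching as soon as
\begin{equation}\label{eq:horo}
(\beta_1)_*m=(\beta_2)_*m .
\end{equation}

Let $m$ be uniform on each sphere of $\mathcal A,\mathcal B,\mathcal C$, and
zero elsewhere. Let $A(z),B(z),C(z)$ be the generating functions of the
masses of these spheres. On a sphere of $\mathcal A$ or $\mathcal B$, the
proportion of vertices with $k\ge j$ is $2^{-j}$ for $0\le j\le n$. So the
average of $z^{n-2k}$ is
\[
cz^n+(1-c)w^n,\qquad\text{where } c=\frac{z^2}{2z^2-1},\quad w=\frac1{2z}.
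\]
Thus \eqref{eq:horo} says that for $|z|=1$,
\begin{multline*}
z^5\bigl(cA(z)+(1-c)A(w)\bigr)+z^9B(z)+z^7C(z)\\
=z^4A(z)+cB(z)+(1-c)B(w)+z^2C(z).
\end{multline*}
Take $A(z)=32z^5B(z)$. The terms in $w$ cancel, and the equation becomes
\[
(1-z^5)\,C(z)=(1+2z^2+4z^4+8z^6-31z^7+16z^8)\,B(z).
\]
For any $\lambda\in(0,1)$ this has the solution
\begin{align*}
B(z)&=\frac{1+z+z^2+z^3+z^4}{1-\lambda z},\\
C(z)&=\frac{1+z+3z^2+3z^3+7z^4+7z^5+15z^6-16z^7}{1-\lambda z}.
\end{align*}
Take $\lambda=7/10$. Since $15\lambda+7\lambda^2+7\lambda^3>16$, all the
coefficients are non-negative. We obtain a matching in which the vertices at
distance $n$ from $o$ have mass $O(\lambda^n)$.

\emph{The coupling is integrable.}
Take the coupling of Proposition \ref{prop:hyp}. A point of it assigns an
isometry $g\in\Delta$ to each piece of the universal cover of $M$. Let
$n=d(o,g^{-1}o)$. Then $g$ is represented by a matrix over $\Z[i]$ whose
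determinant has absolute value $O(2^{n/2})$. So it displaces horoballs by at
most $\frac n2\log2+O(1)$.

Follow $g$ by the nearest point retraction to the neutered space. The result
is $O(2^{n/2})$--Lipschitz for the path metrics. On a plane between two
pieces, the two affine maps differ by a bounded translation, by the
construction of the joinings. So the maps on the two pieces differ there by
$O((n+1)2^{n/2})$, where $n$ is the larger of the two distances. The same
bounds hold for the inverse isometries.

At each piece, and for either degree, the probability of the value $n$ is
$O(\lambda^n)$. Since $\lambda\sqrt2<1$, all these bounds are integrable. A
path from a base point to one of its translates crosses finitely many pieces.
So the image of the base point defines an integrable section, in both
directions.

Finally, siblings with only hyperbolic pieces are homeomorphic, and
commensurable groups are quasi-isometric. This gives the last assertion of
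the theorem.
\end{proof}

\end{document}
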